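# Primes $p^2+h$ and $n^2+h$ for almost all $h$ below the square-root barrier

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

For integers $k\ge2$ and $h\ge1$, put
$$\Psi_k^*(X,h)=\sum_{n^k\le X}\Lambda(n)\Lambda(n^k+h),\qquad \Psi_k(X,h)=\sum_{n^k\le X}\Lambda(n^k+h).$$
One seeks the Hardy–Littlewood asymptotic formula for almost all $h\le H$, with $H$ as small as possible.

**Previous results.** For $\Psi_k^*$, Liu–Zhan [8] (for $k=2$) and Bauer [2] reached $H\ge X^{1-1/(2k)+\varepsilon}$. Suzuki [13] reached $H\ge X^{1-1/k+\varepsilon}$, the best range I know of. For $\Psi_2$, Baier–Zhao [1] reached $H\ge X^{1/2+\varepsilon}$; see also Perelli–Zaccagnini [10].

For $k=2$ the exponent $1/2$ is a natural barrier, since below it the intervals $[n^2,n^2+H]$ with $n\asymp X^{1/2}$ are disjoint. Grimmelt, Merikoski, Pandey and Pascadi [4] recently passed this barrier for $\Psi_2$. They obtain:

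- the expected count up to a factor $1+O(\nu)$ when $H=X^{1/2-\nu}$, hence an asymptotic formula when $H=X^{1/2-o(1)}$;
- a lower bound of the correct order when $H\ge X^{2/5}$.

Their theorems do not treat prime $n$.

**New results.** Let $\rho_h(p)$ count the roots of $x^2+h$ modulo $p$, and let $\rho_h^*(p)$ count the nonzero roots. Put
$$\mathfrak S^*(h)=\prod_p\frac{1-\rho^*_h(p)/(p-1)}{1-1/p},\qquad \mathfrak S(h)=\prod_p\frac{1-\rho_h(p)/p}{1-1/p}.$$

**Theorem 1.** *Let $\varepsilon,C>0$ and $X^{13/29+\varepsilon}\le H\le X^{3/5}$. For all but $O(H(\log X)^{-C})$ positive integers $h\le H$,*
$$\Psi_2^*(X,h)=\mathfrak S^*(h)X^{1/2}+O\Big(\frac{X^{1/2}}{(\log X)^{C}}\Big),\qquad \Psi_2(X,h)=\mathfrak S(h)X^{1/2}+O\Big(\frac{X^{1/2}}{(\log X)^{C}}\Big).$$

Larger $H$ are covered by [13]. Thus the exponent $1/2$ in Suzuki's theorem for $k=2$ drops to $13/29=0.448\ldots$. The second formula extends the range of the asymptotic formula of [4] by a power of $X$, and saves any power of $\log X$. I do not improve the case $k\ge3$, or the range of the lower bound in [4].

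Both formulas follow from an estimate with arbitrary weights on $n$. Write $n\sim N$ for $N<n\le2N$, let $c_q$ be the Ramanujan sum, and put
$$\Lambda_P(m)=\sum_{q\le P}\frac{\mu(q)}{\varphi(q)}c_q(m).$$

**Theorem 2.** *Let $\varepsilon,C>0$, $L=\log N$ and $P=L^{C_1}$, where $C_1$ is fixed and sufficiently large in terms of $C$. If $N^{26/29+\varepsilon}\le H\le N^{4/3}$ and $|\xi_n|\le1$, then*
$$\sum_{h\sim H}\Big|\sum_{n\sim N}\xi_n(\Lambda-\Lambda_P)(n^2+h)\Big|^2\ll HN^2L^{-C}.$$

**Method.** As in [4], we use Type I sums, Type II sums and divisor sums. There are two new estimates.

1. The map $(a,n,b)\mapsto(a,n+ar,b+2rn+ar^2)$ preserves $ab-n^2$ and is nearly a translation in the variable $\sqrt b$. This gives a Type II estimate (§3). It covers the case of four factors of size $X^{1/4}$, which is the obstruction in [4].
2. For divisor sums (§4), we apply Cauchy–Schwarz over $\Gamma_0(d)$-classes of binary quadratic forms. This requires no smoothness in $n$.

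The use of quadratic forms for such sums goes back to Hooley [5]; see also [3]. Keeping $h$ and one factor outside Cauchy–Schwarz also occurs in the factorable Type I estimate of [4].

**Notation.** We may assume $\varepsilon<10^{-3}$. In §§2–5 we assume the hypotheses of Theorem 2 and put
$$E=N^{3/29},\qquad U=E^{13/3}=N^{13/29},\qquad U_1=U^2N^{\varepsilon/2}=N^{1+\varepsilon/2}/E.$$
Thus $H\ge N^{1+\varepsilon}/E$.

We write $Y\lessapprox Z$ for $|Y|\le N^{o(1)}Z$. Exponents in $L^{O(1)}$ are absolute, and in particular independent of $C_1$. A sequence is *divisor-bounded* if it is $\ll(\tau(m)L)^{O(1)}$. Fix smooth even functions $w,\psi\ge0$ with $1_{[-1,1]}\le w\le1_{[-2,2]}$, $\operatorname{supp}\psi\subset[-1,1]$ and $\int\psi=1$.

**Quoted results.** We use textbook tools [7], including the large sieve, mean value theorems, van der Corput's estimates and zero-free regions. We also use the following.

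- **(S)** Shiu [11]: for fixed $j\geq 1$ and $\nu>0$, and $x^\nu\le y\le x$, we have $\sum_{x<m\le x+y}\tau(m)^j\ll y(\log x)^{2^j-1}$.
- **(H)** Hörmander [12, Ch. IX, §1]: let $\Psi$ be smooth and supported in a fixed square. Let $\Psi$ and the real function $\phi$ have bounded derivatives there, with $|\phi_{xy}|\gg1$. Then the operator with kernel $\Psi(x,y)e(Z\phi(x,y))$ has norm $O(|Z|^{-1/2})$ on $L^2(\mathbb R)$.
- **(W)** By Poisson summation and Weil's bound, for such $\Psi$, for $Z>0$ and for $(l,c)=1$,
$$\sum_{xy\equiv l\ (c)}\Psi(x/Z,y/Z)=\frac{\varphi(c)}{c^2}Z^2\iint\Psi+O(c^{1/2+o(1)}).$$
- **(M)** Montgomery [9, Theorem 12.2]: for $1/2\le\sigma\le1$, $Q\geq 1$ and $T\ge2$,
$$\sum_{q\le Q}\ \sum_{\chi\bmod q}^{*}N(\sigma,T,\chi)\ll(Q^2T)^{3(1-\sigma)/(2-\sigma)}(\log QT)^{14}.$$

## 2. Test functions and Type I sums

Let $\mathfrak M$ be the set of $\phi\in\mathbb R/\mathbb Z$ with $\|q\phi\|\le P/H$ for some $q\le P$. In §§2–5, $\eta$ is a function on $\mathbb Z$, supported on $h\sim H$, such that
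$$|\eta|\le1,\qquad\int_{\mathfrak M}|\hat\eta|^2\le H/P,\qquad\text{where }\hat\eta(\phi)=\sum_h\eta(h)e(-h\phi).\tag{1}$$

**Lemma 3.** *Let $1/2\le A\le U_1$ and $\theta\in\mathbb R$. If $A\ge P^{1/2}$ or $\theta=0$, then*
$$\sum_{a\sim A}\ \sum_{n\bmod a}\Big|\sum_b\eta(ab-n^2)e(b\theta)\Big|^2\ll H^2LP^{-1/4}.$$

*Proof.* Put $M=H/A\ge N^{\varepsilon/2}$ and $x_{a,\nu}=|\sum_b\eta(ab-\nu)e(b\theta)|\ll M$. Expanding the square gives
$$\begin{aligned}\sum_{a\sim A}\sum_{\nu\bmod a}x_{a,\nu}^2&=\sum_{a\sim A}\sum_tw(t/M)e(t\theta)\sum_h\eta(h+at)\overline{\eta(h)}\\&\ll M\int_0^1|\hat\eta(\phi)|^2\sum_{a\sim A}(1+M\|a\phi+\theta\|)^{-2}\,d\phi.\end{aligned}$$

If $\phi\notin\mathfrak M$, Dirichlet's theorem gives a reduced fraction $u/q$ with $P<q\le H/P$ and $|\phi-u/q|\le q^{-2}$. The last sum over $a$ is then
$$\ll(1+A/q)(1+q/M)\ll1+A/P.$$
This is $O(AP^{-1/2})$ if $A\ge P^{1/2}$. If $A<P^{1/2}$ and $\theta=0$, the same bound holds because $M\|a\phi\|\ge P^{1/2}$. Using (1) on $\mathfrak M$, we get $\sum x_{a,\nu}^2\ll H^2P^{-1/2}$.

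The congruence $n_1^2\equiv n_2^2\pmod a$ has at most $2a\tau(a)$ solutions. By Cauchy–Schwarz, the sum in the lemma is $\ll(A^2L)^{1/2}(M^2H^2P^{-1/2})^{1/2}$. ∎

Taking $\theta=0$ and applying Cauchy–Schwarz gives the Type I estimate
$$\sum_{a\le U_1}\tau(a)^{O(1)}\sum_{n\sim N}\Big|\sum_b\eta(ab-n^2)\Big|\ll NHL^{O(1)}P^{-1/8}.\tag{2}$$

## 3. Type II sums

In this section $U\le A\le U_1$, and
$$B=N^2/A,\qquad M=H/A,\qquad R=\lfloor P^{1/50}\rfloor,\qquad T=EN^{1-\varepsilon/2}.$$
Note that $N^{\varepsilon/2}\le M\le N^{0.9}$ and $A\le N^{0.9}$.

**Lemma 4.** *Let $1\le r\le2R$ and $S(y)=\sum_{a\sim A}e(ry\sqrt{a/A})$. Let $I\subset[B/3,6B]$ be an interval of length at most $N$. For any complex numbers $x_b$,*
$$\int_{R^4\le|y|\le T}|S(y)|\,\Big|\sum_{b\in I}x_be(y\sqrt{b/A})\Big|^2dy\ll ANR^{-4}\sum_b|x_b|^2.$$

*Proof.* The numbers $\sqrt{b/A}$ are $\gg1/N$ apart. By the mean value theorem, those $y$ with $|S(y)|\le A/E$ contribute $\ll AN^{1-\varepsilon/2}\sum|x_b|^2$. Let $S_1=|S|$ on the rest of the range, and let $S_1=0$ elsewhere.

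The Kusmin–Landau inequality and the exponent pairs $(\frac12,\frac12)$ and $(\frac16,\frac23)$ give
$$S(y)\ll A/|y|+\min\big(|ry|^{1/2},\ |ry|^{1/6}A^{1/2}\big).$$
Since $T\le N^{32/29}$ and $A^3\ge N^{39/29}$, we have $S_1\ll AR^{-4}$.

Suppose that $|S|\ge V\ge A/E$ at $Z$ points which are 1-separated and lie in an interval of length $T_0$. The Halász–Montgomery inequality gives
$$ZV^2\ll A\big(AL+Z(rT_0)^{1/2}\big).$$
Hence $Z\ll LA^2/V^2$ if $T_0$ is a small multiple of $V^4/(rA^2)$. Following Huxley [6], we subdivide longer intervals. In an interval $\mathcal J$ of length $O(jA)$, the set where $|S|\ge V$ then has measure $\lessapprox A^2V^{-2}+jA^5V^{-6}$. Summing over dyadic $V$ gives
$$\int_{\mathcal J}S_1\lessapprox AE+jE^5.\tag{3}$$

Fix $b_0\in I$, and put $N_0=2\sqrt{Ab_0}\asymp N$ and
$$J(y)=\sum_bw\Big(\frac{b-b_0}N\Big)e(y\sqrt{b/A}).$$
For $f$ supported in $[-T,T]$, expanding the square and using the AM–GM inequality gives
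$$\sum_{b\in I}\Big|\int f(y)S_1(y)^{1/2}e(y\sqrt{b/A})\,dy\Big|^2\le\iint|f(y)|^2S_1(y')|J(y-y')|\,dy'dy.$$
By duality, it suffices to show that
$$\Delta:=\sup_{|y|\le T}\int|J(y-y')|S_1(y')\,dy'\ll ANR^{-4}.$$

Apply Poisson summation to $J(y)$, for $|y|\le 2T$. The phase in the $j$-th integral has derivative $(y-2j\sqrt{Ab})/(2\sqrt{Ab})$, and $2\sqrt{Ab}=N_0+O(A)$ on the support.

- If $|y-jN_0|$ exceeds a large multiple of $|j|A$, integration by parts bounds the integral by $O_i(N(1+|y-jN_0|)^{-i})$ for every $i$. This bound always holds for $j=0$.
- In the remaining cases $1\le|j|\asymp|y|/N\ll EN^{-\varepsilon/2}$. The second derivative is then $\asymp|j|/B$ in size, so the integral is $O(N(|j|A)^{-1/2})$.

By (3),
$$\Delta\ll ANR^{-4}+N^{o(1)}\sum_{1\le j\ll EN^{-\varepsilon/2}}\frac{N(AE+jE^5)}{\sqrt{jA}}.$$
The last sum is $\ll N^{1-\varepsilon/4}(A^{1/2}E^{3/2}+A^{-1/2}E^{13/2})\ll AN^{1-\varepsilon/4}$, because $A\ge E^{13/3}$. ∎

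**Proposition 5.** *If $\beta$ is divisor-bounded, then*
$$\sum_{a\sim A}\sum_{n\sim N}\Big|\sum_b\beta_b\,\eta(ab-n^2)\Big|^2\ll\frac{NH^2}{A}L^{O(1)}P^{-1/100}.$$

*Proof.* We may assume that $\beta$ is supported in $[B/2,5B]$. Write $h=ab-n^2$ and $g_t(b)=\beta_{b+t}\overline{\beta_b}$. The sum equals
$$\sum_{|t|\le M}\ \sum_{a\sim A}\sum_{n\sim N}\sum_bg_t(b)\,\eta(h+at)\overline{\eta(h)}.\tag{4}$$
Put $Y=NR^{-10}$ and $\kappa(y)=Y^{-1}\psi(y/Y)\sum_{q\le4R}c_q(y)$. Split $g_t=g_t^\sharp+g_t^\flat$, where
$$g_t^\sharp(b)=\sum_y\kappa(y)g_t(b-y).$$

**Step 1: the contribution of $g_t^\sharp$.** This is
$$\sum_y\kappa(y)\sum_{a,n}\Big|\sum_b\beta_{b-y}\,\eta(ab-n^2)\Big|^2,$$
and $\kappa\ll R^{12}/N$. Divide the range of $n^2/a$ into $O(N/A)$ intervals of length $N$. On each of them, only the restriction $\beta'$ of $\beta$ to an interval of length $O(N)$ matters. Moreover, for each $a$ the variable $n$ meets each class modulo $a$ only $O(1)$ times.

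Extend the sum over $y$ to $\mathbb Z$ and apply Parseval. By Lemma 3 and (S), each interval contributes
$$\ll\frac{R^{12}}N\int_0^1|\widehat{\beta'}(\theta)|^2\sum_{a\sim A}\sum_{n\bmod a}\Big|\sum_b\eta(ab-n^2)e(b\theta)\Big|^2d\theta\ll R^{12}H^2L^{O(1)}P^{-1/4}.$$
This suffices, since $R^{12}P^{-1/4}\le P^{-1/100}$.

**Step 2: properties of $g=g_t^\flat$.** This function is supported in $[B/3,6B]$, and $g\lessapprox1$. We claim that, for intervals $I$,
$$\sum_{b\in I}|g(b)|^2\ll|I|L^{O(1)}\qquad(|I|\ge M),\tag{5}$$
$$\sum_{b\in I,\ b\equiv l\ (q)}g(b)\ll NR^{-8}L^{O(1)}\qquad(q\le4R).\tag{6}$$

For (5), we may take $|I|=M$, and (S) handles $g_t$. Write $g_t^\sharp(b)=\sum_\alpha\gamma_\alpha(b)e(\alpha b)$, where $\alpha$ runs over the Farey fractions of order $4R$ modulo 1 and
$$\gamma_\alpha(b)=Y^{-1}\sum_{b'}g_t(b')\psi((b-b')/Y)e(-\alpha b').$$
The large sieve and (S) give $\sum_\alpha|\gamma_\alpha(b)|^2\ll L^{O(1)}$. On $I$, each $\gamma_\alpha$ is constant up to an error $\lessapprox M/N\le N^{-0.1}$. The dual large sieve now gives (5).

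For these $\alpha$, Poisson summation gives $\sum_y\kappa(y)e(\alpha y)=1+O(N^{-10})$. Therefore only values of $g_t$ within $Y$ of an endpoint of $I$ contribute appreciably to $\sum_{b\in I}g(b)e(\alpha b)$. Since $\sum|\kappa|\ll R^2$, this sum is $\ll R^2YL^{O(1)}$. This proves (6).

**Step 3: shifting.** Let $\Sigma$ be the inner triple sum of (4), with $g$ in place of $g_t$. It remains to prove that $\Sigma\ll NHL^{O(1)}R^{-1/2}$.

Put $b_r=b+2rn+ar^2$, so that $ab_r-(n+ar)^2=h$. Replacing $g(b)$ by the mean of $g(b_r)$ over $r=2,4,\dots,2R$ changes $\Sigma$ only by boundary terms. These total $\lessapprox A^2M=AH$, which is acceptable. Put
$$T_r=\sum_{a\sim A}\sum_{n>0}\sum_bw\Big(\frac{h\sqrt{A/a}}{2H}\Big)g(b_r)\overline{g(b)}.$$
The weight equals 1 for $h\sim H$ and is invariant under the shifts. All nonzero terms have $n\asymp N$. By Cauchy–Schwarz, the squared modulus of the modified sum is
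$$\ll NH\Big(\frac{T_0}R+\max_{0<r<2R,\ 2\mid r}|T_r|\Big).$$
By (5), $T_0\ll NHL^{O(1)}$. So it suffices to prove $T_r\ll NHL^{O(1)}/R$ for the other $r$.

**Step 4: the variable $\sqrt b$.** As $r$ is even, $n\mapsto b'=b_r$ is a bijection from $\mathbb Z$ onto the class $b'\equiv b\pmod{2r}$. Cut $[B/3,6B]$ into $O(N/A)$ equal intervals of length between $N/2$ and $N$. Only $O(RN/A)$ pairs of intervals $I\ni b$, $I'\ni b'$ contribute, namely those at distance $O(RN)$.

Fix such a pair and a point $b_0\in I$. Put $F=Ab_0/(rH)\asymp N^2/(rH)$ and
$$\delta=\sqrt b+r\sqrt a-\sqrt{b'}=\frac{2r(\sqrt{ab}-n)}{\sqrt b+r\sqrt a+\sqrt{b'}}.$$
Suppose that one of $1_{n>0}\,w(h\sqrt{A/a}/(2H))$ and $w(F\delta/\sqrt A)$ is nonzero. Then $n=\sqrt{ab}+O(H/N)$, and hence
$$\delta=\frac{rh}{2b_0\sqrt a}\big(1+O(RA/N)\big).$$
We may therefore replace the first weight by the second, with total error $\lessapprox AH$.

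By Fourier inversion, the pair $(I,I')$ now contributes
$$\frac1F\sum_{l\bmod 2r}\int\hat w(y/F)S(y)G_{I',l}(y)\overline{G_{I,l}(y)}\,dy,\qquad G_{I,l}(y)=\sum_{\substack{b\in I\\ b\equiv l\ (2r)}}g(b)e(-y\sqrt{b/A}).$$
Since $F\ll TN^{-\varepsilon/2}$, the range $|y|>T$ is negligible. Thus
$$T_r\ll\frac{R^3H}{AN}\max_{I,l}\int_{|y|\le T}|S(y)||G_{I,l}(y)|^2dy+AHN^{o(1)}.$$
For $|y|\le R^4$, partial summation and (6) give $G_{I,l}(y)\ll NR^{-4}L^{O(1)}$. For larger $|y|$ we use Lemma 4 and (5). Each range contributes $\ll AN^2R^{-4}L^{O(1)}$ to the integral, as required. ∎

## 4. Divisor sums

**Proposition 6.** *Let $W$ be a fixed smooth real function supported in $[1/8,2]$, with $\int W(x)\,dx/x=0$. Let $d\le5E^2N^{-\varepsilon}$ be a positive integer, and let $U_1/(4dN)\le\lambda\le d^{-1/2}$. Then*
$$\Sigma:=\sum_{n\sim N}\Big|\sum_{a,b}W\Big(\frac a{\lambda n}\Big)\eta(dab-n^2)\Big|\lessapprox\frac{NH}dN^{-\varepsilon/12}.$$

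*Proof.* Put
$$K=E^6N^{-\varepsilon},\qquad V=\lambda\sqrt K,\qquad V_0=N^{\varepsilon/2},\qquad\vartheta=\sqrt{HK}/N.$$
The hypotheses give
$$V\gg N^\varepsilon,\qquad d^3\ll KN^{-2\varepsilon},\qquad\vartheta^2\le N^{-4/87}.\tag{7}$$
For $Q=(a,n,b)\in\mathbb Z^3$, write $h=dab-n^2$. Then $\Sigma=\sum_Q\eta(h)F(Q)$, where $F(Q)=\xi_nW(a/(\lambda n))$ for suitable $|\xi_n|\le1$ supported on $n\sim N$.

**Step 1: Cauchy–Schwarz over classes.** When $a,h>0$, attach to $Q$ the point $z_Q=(n+i\sqrt h)/(da)$. Let
$$\gamma=\begin{pmatrix}p&q\\dv&s\end{pmatrix}\in\Gamma_0(d).$$
(In this section $p$ need not be prime.) Then $\gamma z_Q=z_{\gamma Q}$, where $\gamma Q=(a',n',b')$ has the same $h$ and
$$a'=s^2a+2svn+dv^2b,\qquad n'=dqsa+(ps+dqv)n+dpvb,\qquad b'=dq^2a+2pqn+p^2b.$$
Put $m=sa+vn$. Direct calculation gives
$$m=pa'-vn',\qquad aa'=m^2+v^2h,\qquad\mathbf j(\gamma,Q):=dvz_Q+s=\frac{m+iv\sqrt h}a.\tag{8}$$

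We first count orbits. The triple $Q$ corresponds to the form $dax^2-2nxy+by^2$. There are $\lessapprox\sqrt h$ classes of positive forms of discriminant $-4h$ under $SL_2(\mathbb Z)$. Each class gives at most as many $\Gamma_0(d)$-orbits as it has zeros in $\mathbb P^1(\mathbb Z/d\mathbb Z)$.

A quadratic congruence of discriminant $-4h$ has at most $2(l,4h)$ roots modulo a prime power $l$. So the number of zeros is $\lessapprox(d,4h)$. In total there are $\lessapprox H^{3/2}$ orbits with $h\sim H$.

Consider an orbit $O$ with base point $Q_0$ and stabiliser of order $\iota$. Taking angles in $(-\pi,\pi]$, we have
$$\sum_{Q\in O}F(Q)=\frac1{\iota\vartheta}\int_{\mathbb R/2\pi\mathbb Z}\sum_\gamma F(\gamma Q_0)\,\psi\Big(\frac{\arg\mathbf j(\gamma,Q_0)-x}\vartheta\Big)dx.$$
Apply Cauchy–Schwarz in $O$ and $x$, and use the cocycle relation for $\mathbf j$. Let $\psi_2=\psi*\psi$, and fix a smooth $\omega$ with $1_{[1,2]}\le\omega\le1_{[1/2,3]}$. Each orbit contributes a nonnegative amount, so we may insert $\omega$ and drop $1/\iota$. We obtain
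$$\Sigma^2\lessapprox\frac{HN}{\sqrt K}\sum_\gamma T(\gamma),\qquad T(\gamma)=\sum_Q\omega\Big(\frac hH\Big)F(Q)\overline{F(\gamma Q)}\,\psi_2\Big(\frac{\arg\mathbf j(\gamma,Q)}\vartheta\Big).$$
It suffices to prove
$$\sum_\gamma T(\gamma)\lessapprox\frac{HN\sqrt K}{d^2}N^{-\varepsilon/6}.\tag{9}$$

**Step 2: small $v$.** In a nonzero term, (8) shows that $a,a',m$ are positive and $\asymp\lambda N$, and that $|v|\ll V$.

There are $\lessapprox NH/d$ relevant triples $Q$. Given $Q$ and $v$, there are $O(1)$ choices of $s$. The bottom row determines $\gamma$ up to a translation, which changes $n'$ by a multiple of $da'$. So the terms with $|v|\le V_0$ contribute
$$\lessapprox\frac{NH}dV_0\Big(1+\frac1{d\lambda}\Big).$$
By (7), this is acceptable in (9).

For $|v|>V_0$, (8) lets us restrict to the set $\mathcal G$ of those $\gamma$ with
$$V_0<|v|\ll V,\qquad\lambda p/v\in[1/4,16],\qquad-\lambda s/v\in[1/4,16].$$
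Put $k=-ps\asymp v^2/\lambda^2$. Then $N^\varepsilon\ll k\ll K$ and $k+1=-dqv$. Each $k$ therefore arises from $\lessapprox1$ matrices, and
$$\sum_{\gamma\in\mathcal G}k^{-1/2}\lessapprox\sqrt K/d.\tag{10}$$

**Step 3: Poisson summation.** Fix $\gamma\in\mathcal G$. Put $g_1=(p,s)$ and $g_2=(q,v)$. Since $(ps,dqv)=1$, we have
$$g:=g_1g_2=(qs,pv)=(qp,sv).$$
Also $dg\ll K\sqrt d\ll N^{21/29}$.

The image of $\mathbb Z^3$ under $Q\mapsto(n,n')$ is given by $n'\equiv(ps+dqv)n\pmod{dg}$. That is, it is the lattice
$$\mathcal L=\{(n,n'):\ g_1\mid n+n',\ \ dg_2\mid n'-n\}.$$
The kernel is generated by $(pv/g,0,-qs/g)$, where the linear form $u=m/v$ takes the value $-k/g$. Hence $\ell(n,n')=gu/k\bmod1$ is a well-defined homomorphism $\mathcal L\to\mathbb R/\mathbb Z$. For fixed $(n,n')$, the variable $u$ runs over $(k/g)(\ell(n,n')+\mathbb Z)$.

If $(n,n')=(0,dg)$, then $qsa+pvb=g$ and $gu/k=-ga/(pv)$. So $\ell(0,dg)$ has order $|pv|/g$. The same calculation with $\gamma^{-1}$ shows that $\ell(dg,0)$ has order $|sv|/g$. Thus
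$$\ell(0,dg)\text{ and }\ell(dg,0)\text{ both have order }\asymp\lambda k/g.\tag{11}$$

By (8), $kh=(n-u)(n'+u)-ku^2$. Since $m>0$, this gives
$$u=\frac{n-n'+\operatorname{sgn}(v)\sqrt{\mathcal D}}{2(k+1)},\qquad\mathcal D=(n-n')^2+4(k+1)(nn'-kh),\qquad\Big|\frac{\partial u}{\partial h}\Big|=\frac k{\sqrt{\mathcal D}}.$$
Here $kh\ll\vartheta^2N^2$, so $\mathcal D\asymp kN^2$. Apply Poisson summation in $u$, and change variable to $h$:
$$T(\gamma)=g\sum_{j\in\mathbb Z}\int\omega\Big(\frac hH\Big)\sum_{(n,n')\in\mathcal L}\xi_n\overline{\xi_{n'}}\,\frac{\Phi}{\sqrt{\mathcal D}}\,e\Big(\frac{jgu}k-j\ell(n,n')\Big)dh,\tag{12}$$
where
$$\Phi=W\Big(\frac{v(u-n)}{s\lambda n}\Big)W\Big(\frac{v(u+n')}{p\lambda n'}\Big)\psi_2\Big(\frac{\arctan(\sqrt h/u)}\vartheta\Big).$$

As functions of $(n/N,n'/N,h/H)\in[1/2,3]^3$, both $\Phi$ and $N\sqrt{k/\mathcal D}$ have bounded derivatives of every order. Also, for fixed $h$,
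$$u=\pm Nk^{-1/2}\phi(n/N,n'/N),$$
where $\phi(x,y)=\sqrt{xy}+o(1)$ in every $C^i$ norm.

**Step 4: the terms $j\ne0$.** Since $H\ge N^{1+\varepsilon}/E$, integration by parts in $h$ shows that the terms with $|j|>E\sqrt k/g$ are negligible. For the others, fix $h$ and a dyadic range $|j|\sim J$, and put $Z=JgN/k^{3/2}$. Then
$$N^{2/29}\ll Z\ll EN/k.$$

Split $\mathcal L$ into its $dg$ cosets modulo $(dg\mathbb Z)^2$. On one coset write $n=n_0+dgx$, and put
$$X_0=N/(dg),\qquad\Xi(\theta)=\sum_x\xi_{n_0+dgx}e(x\theta).$$
Define $\Xi'$ similarly from $\overline{\xi_{n'}}$.

Multiply the kernel $\Phi\mathcal D^{-1/2}e(jgu/k)$ by $\omega(n/N)\omega(n'/N)$, and apply Fourier inversion in $(n/N,n'/N)$. The Fourier transform is negligible outside a square of side $O(Z)$ centred at the origin. By (H) and Plancherel, it is the kernel of an operator of norm $\ll Z^{-1/2}/(N\sqrt k)$. So, up to a negligible error, the sum over the coset is
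$$\ll\frac{X_0Z^{-1/2}}{N\sqrt k}\int_{|\theta|\ll Z/X_0}\Big(|\Xi(\theta-j\ell(dg,0))|^2+|\Xi'(\theta-j\ell(0,dg))|^2\Big)d\theta.$$

By (11), as $j$ varies, the number of times these intervals cover any point of $\mathbb R/\mathbb Z$ is
$$\ll\Big(1+\frac{Jg}{\lambda k}\Big)\Big(1+\frac{\lambda kZ}{gX_0}\Big).$$
Also $\int_0^1(|\Xi|^2+|\Xi'|^2)\ll X_0$. Hence the range $|j|\sim J$ contributes to (12)
$$\begin{aligned}&\ll\frac{HN}{d\sqrt k}\,Z^{-1/2}\Big(1+\frac{Z\sqrt k}{\lambda N}\Big)\Big(1+\frac{\lambda dkZ}N\Big)\\&\ll\frac{HN}{d\sqrt k}\Big(N^{-1/29}+\frac{\lambda^{-1}E^{1/2}+(dEK)^{1/2}+dE^{3/2}}{N^{1/2}}\Big)\ll\frac{HN}{d\sqrt k}N^{-1/29}.\end{aligned}$$
Here we used $E^{-3}\ll\lambda\le d^{-1/2}$, $d\ll E^2$ and $K\le E^6$. By (10), this is acceptable in (9).

**Step 5: the term $j=0$.** Only pairs with $d\mid n'-n$ occur, and for these
$$g\,1_{\mathcal L}(n,n')=\sum_{f_1\mid g_1}\sum_{f_2\mid g_2}c_{f_1}(n+n')\,c_{f_2}\Big(\frac{n'-n}d\Big).$$
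We have $|c_f(x)|\le(f,x)$ and $f_2\ll N/d$. So for each $f_1,f_2$, the absolute values of the summand add up to $\lessapprox N^2/d$ over $n,n'\sim N$. It therefore remains to prove
$$\sum_{f_1,f_2}\sup_{n,n',h}|\mathcal M_{f_1,f_2}|\lessapprox\frac{\sqrt K}dN^{-\varepsilon/6},\qquad\mathcal M_{f_1,f_2}=\sum_{\substack{\gamma\in\mathcal G\\f_1\mid g_1,\ f_2\mid g_2}}\Phi\sqrt{\frac{nn'}{\mathcal D}}.\tag{13}$$

In this sum $f_1^2\mid k$ and $df_2^2\mid k+1$. Estimating trivially as in (10), the pairs with $\max(f_1,f_2)>N^{\varepsilon/6}$ contribute
$$\lessapprox\sum_{N^{\varepsilon/6}<f\ll\sqrt K}\Big(\frac1f+\frac{\sqrt K}{df^2}\Big),$$
which is acceptable. For each of the other pairs we show that $\mathcal M_{f_1,f_2}\lessapprox\sqrt K\,d^{-1}N^{-\varepsilon/2}$. This will prove (13).

Put $\sigma=N\sqrt{h/(Hnn')}\asymp1$. Since $k^{-1/2}+\vartheta^2\ll N^{-\varepsilon/2}$, we have
$$\Phi\sqrt{\frac{nn'}{\mathcal D}}=\frac1{2\sqrt k}\Big(W\Big(\frac{|v|}{\lambda|s|}\Big)W\Big(\frac{|v|}{\lambda|p|}\Big)\psi_2\big(\sigma\sqrt{k/K}\big)+O(N^{-\varepsilon/2})\Big).$$
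The error is acceptable by (10). In the main term, the two signs of $v$ contribute equally. The weights enforce all the size conditions defining $\mathcal G$ except $|v|>V_0$.

Fix $v>V_0$ with $f_2\mid v$. Then $|p|,|s|$ run over multiples of $f_1$ with $|ps|\equiv-1\pmod{df_2v}$. We apply (W). By (7), the errors total
$$\lessapprox\sum_{v\ll V,\ f_2\mid v}\frac\lambda v(df_2v)^{1/2}\ll\lambda(dV)^{1/2}\le(K/d)^{1/4}\ll\frac{\sqrt K}dN^{-\varepsilon/2}.$$
After the substitution $x=v/(\lambda|s|)$, $y=v/(\lambda|p|)$, the main terms total
$$\frac1{f_1^2f_2d\lambda}\iint W(x)W(y)\sum_{v>V_0}\varrho(v)\,\psi_2\Big(\frac{\sigma v}{V\sqrt{xy}}\Big)\frac{dx\,dy}{(xy)^{3/2}}.\tag{14}$$
Here $\varrho(v)=\varphi(df_2v)/(df_2v)$ if $f_2\mid v$ and $(f_1,df_2v)=1$, and $\varrho(v)=0$ otherwise.

We can write $\varrho(f_2v)=\varrho(f_2)\sum_{l\mid v}\varrho'(l)$ with $|\varrho'(l)|\le(l,f_1)/l$. Hence $\sum_{v\le t}\varrho(v)=\varrho_0t+O(N^{o(1)})$ for $t\le N$, with a constant $0\le\varrho_0\le1$. By partial summation, the sum over $v$ in (14) is
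$$\varrho_0\sigma^{-1}V\sqrt{xy}\int_0^\infty\psi_2+O(V_0).$$
The first term contributes zero, because $\int W(x)\,dx/x=0$. The second contributes $\ll V_0/(d\lambda)\ll\sqrt K\,d^{-1}N^{-\varepsilon/2}$. This proves (13), and hence (9). ∎

## 5. Proof of Theorem 2

**Proposition 7.** *For $f=\Lambda$ and for $f=\Lambda_P$,*
$$\sum_{n\sim N}\Big|\sum_h\eta(h)f(n^2+h)\Big|\ll NHL^{O(1)}P^{-1/200}.\tag{15}$$

*Proof.* Here $*$ denotes Dirichlet convolution, and $\alpha,\beta$ are divisor-bounded. Only arguments in $(N^2,5N^2)$ matter. The bound (15) holds in the following two cases.

- **Type I:** $f=\alpha*1$ or $f=\alpha*\log$, with $\alpha$ supported in $[1,U_1]$. This follows from (2), since $\log b=\log(n^2/a)+O(H/N^2)$.
- **Type II:** $f=\alpha*\beta$, with $\alpha$ supported in $(U,U_1]$. This follows from Proposition 5 and Cauchy–Schwarz.

The formula $c_q(m)=\sum_{a\mid(q,m)}a\mu(q/a)$ shows that $\Lambda_P$ is of Type I.

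For $\Lambda$ we use a variant of the identities of Vaughan and Heath-Brown. Let $\mu_0,\Lambda_0$ be the restrictions of $\mu,\Lambda$ to $[1,U]$. Put $\Lambda'=\Lambda-\Lambda_0$ and $\theta=(\mu-\mu_0)*1$. Both vanish on $[1,U]$. Expanding $\theta*\theta$ gives
$$\Lambda'=\Lambda'*\theta*\theta+(2\mu_0-\mu_0*\mu_0*1)*(\log-\Lambda_0*1).$$

In the first term all three variables exceed $U$, and at least one is at most $U_1$. Splitting according to the first such variable gives Type II sums. The terms containing $2\mu_0$ are of Type I, as $U^2\le U_1$.

There remain $\mu_0*\mu_0*1*\log$ and $\mu_0*\mu_0*\Lambda_0*1*1$. Multiply their short variables together one at a time. If a partial product exceeds $U$, the first one to do so lies in $(U,U^2]$, and we have a Type II sum. We are left with $\alpha*1*1$ and $\alpha*1*\log$, in variables $d,m_1,m_2$ with $d\le U$.

*Suppose $d>5E^2N^{-\varepsilon}=5N^2/U_1^2$.* Then $m_1m_2<U_1^2$, and there are four cases.

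- If $m_1\le U$, the sum is of Type I.
- If $U<m_1\le U_1$, it is of Type II.
- If $m_1>U_1$ and $U<m_2\le U_1$, it is of Type II.
- If $m_2\le U$, then $m_1>U_1$ holds automatically, and the sum is of Type I.

*Suppose $d\le5E^2N^{-\varepsilon}$.* Put $m=(n^2+h)/d$. Since $1*\log=\frac12\tau\log$ and $\log m=\log(n^2/d)+O(H/N^2)$, it suffices to bound
$$\sum_d|\alpha_d|\sum_{n\sim N}\Big|\sum_m\tau(m)\eta(dm-n^2)\Big|.$$
Choose a smooth $\Omega$ with $\Omega=1$ on $(0,1/2]$ and $\Omega(x)+\Omega(1/x)=1$. Put $\lambda_i=2^{-i}d^{-1/2}$. Then
$$\tau(m)=2\sum_{a\mid m}\Omega\Big(\frac a{\sqrt m}\Big)=2\sum_{a\mid m}\Omega\Big(\frac a{\lambda_0n}\Big)+O\Big(\frac{\tau(m)H}{N^2}\Big).$$
Let $W_0(x)=\Omega(x)-\Omega(2x)$ and $W(x)=W_0(x)-W_0(2x)$. Then $W$ satisfies the hypotheses of Proposition 6. Let $I\geq 0$ be the least integer with $4d\lambda_IN\le U_1$. Telescoping gives
$$\Omega\Big(\frac a{\lambda_0n}\Big)=\sum_{0\le i<I}(i+1)W\Big(\frac a{\lambda_in}\Big)+(\Omega+IW_0)\Big(\frac a{\lambda_In}\Big).$$
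Proposition 6 handles the terms with $i<I$. The last term is $O(L)$ and vanishes unless $da\le U_1$, so (2) handles it. ∎

The next lemma will verify (1) for our test function.

**Lemma 8.** *Let $\chi$ be a character of modulus at most $P$, and let $0\le y\le2H$. For every $C'>0$,*
$$\sum_{n\sim N}\Big|\sum_{n^2<m\le n^2+y}\Lambda(m)\chi(m)-y\,1_{\chi\text{ principal}}\Big|\ll NHL^{-C'}.$$

*Proof.* Take $T=NE=N^{32/29}$. By the explicit formula, the expression inside the absolute value is
$$-\int_0^y\sum_{|\operatorname{Im}\rho|\le T}(n^2+t)^{\rho-1}dt+O(HN^{-\varepsilon}L^2),$$
where $\rho$ runs over the nontrivial zeros of the associated primitive $L$-function.

Split the zeros into $O(L)$ strips $1-x\le\operatorname{Re}\rho<1-x+1/L$ with $x\le1/2$. Include those with $\operatorname{Re}\rho<1/2$ in the group $x=1/2$. By the Vinogradov–Korobov region and Siegel's theorem, only $x\gg L^{-3/4}$ occurs. By (M), a group contains $Z\ll P^2T^{3x/(1+x)}L^{14}$ zeros.

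The first and second derivative tests give $\sum(n^2+t)^{i\upsilon}\ll N/(1+|\upsilon|)+|\upsilon|^{1/2}$ over any subinterval of $(N,2N]$. There are $O(L)$ zeros per unit height. So for each group, expanding the square and summing by parts gives
$$\frac1N\sum_{n\sim N}\Big|\sum_\rho(n^2+t)^{\rho-1}\Big|^2\ll L^2N^{-4x}\big(Z+Z^2N^{-13/29}\big).$$
Up to powers of $L$, the first term is $\ll N^{-20x/29}$. In the second, the inequality $x/(1+x)\le(1+16x)/25$ shows that the exponent of $N$ is
$$\frac{192x}{29(1+x)}-4x-\frac{13}{29}\le\frac{172x-133}{725}\le-\frac{47}{725}.$$
Both terms are smaller than any fixed power of $1/L$. Cauchy–Schwarz finishes the proof. ∎

*Proof of Theorem 2.* Put $G(h)=\sum_{n\sim N}\xi_n(\Lambda-\Lambda_P)(n^2+h)$. For each prime $p$, the mean of $|c_p(n^2+h)|$ over $n\bmod p$ is at most 3. Hence $\sum_{n\sim N}|\Lambda_P(n^2+h)|\ll N(\log P)^3$, and $|G(h)|\le10NL$ for $h\le 2H$ and large $N$. Define
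$$\eta(h)=1_{h\sim H}\,\overline{G(h)}/(10NL).$$

For $q\le P$ and $(u,q)=1$, we have
$$\sum_{n^2<m\le n^2+y}\Lambda_P(m)e(um/q)=\frac{\mu(q)}{\varphi(q)}y+O(P^4).$$
By Lemma 8, the corresponding sum with $\Lambda$ has the same main term on average over $n$. So $\sum_{1\le h\le y}G(h)e(uh/q)\ll NHL^{-C'}$ for all $y\le2H$ and every $C'$.

Partial summation gives $|\hat\eta|\le H/P^2$ on $\mathfrak M$. As $\mathfrak M$ has measure at most $2P^2/H$, condition (1) holds. Proposition 7 now gives
$$\sum_{h\sim H}|G(h)|^2=10NL\sum_h\eta(h)G(h)\ll HN^2L^{O(1)}P^{-1/200}.$$
Taking $C_1$ large proves the theorem. ∎

## 6. Proof of Theorem 1

Let
$$s_h(q)=\frac{\mu(q)}{\varphi(q)}\,\mathbb E_n\,c_q(n^2+h).$$
The mean is over reduced residues modulo $q$ in the case of $\Psi_2^*$, and over all residues in the case of $\Psi_2$. The function $s_h$ is multiplicative, and the relevant singular series is $\mathfrak S_0(h)=\prod_p(1+s_h(p))$. With $\chi_h=\big(\frac{-4h}{\cdot}\big)$, we have
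$$|s_h(p)|\le\frac1p+O(p^{-2}),\qquad s_h(p)=-\frac{\chi_h(p)}p+O(p^{-2})\quad(p\nmid2h).\tag{16}$$

**Lemma 9.** *With $H,P$ as in Theorem 2, for all but $O(HP^{-1/4})$ integers $h\sim H$,*
$$\sum_{q\le P}s_h(q)=\mathfrak S_0(h)+O(P^{-1/8}).$$

*Proof.* As a function of $h$, $s_h(q)$ is a linear combination of the $e(uh/q)$ with $(u,q)=1$. The dual large sieve and (16) give
$$\sum_{h\sim H}\Big|\sum_{P<q\le\sqrt H}s_h(q)\Big|^2\ll H\sum_{q>P}\max_h|s_h(q)|^2\ll HP^{-1/2}.$$
So it suffices to compare $\sum_{q\le\sqrt H}s_h(q)$ with $\mathfrak S_0(h)$.

By (M), only $\lessapprox H^{3/7}$ primitive characters of conductor at most $8H$ have a zero with $\operatorname{Re}z\ge19/20$ and $|\operatorname{Im}z|\le H$. Each induces $\chi_h$ for $O(\sqrt H)$ values $h\sim H$. We discard these $\lessapprox H^{13/14}$ values.

For the other $h$, the Borel–Carathéodory and three-circles theorems give the standard bound $1/L(z,\chi_h)\lessapprox1$ for $\operatorname{Re}z\ge24/25$, $|\operatorname{Im}z|\le H/2$. By (16),
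$$\sum_qs_h(q)q^{-z}=\frac{G_h(z)}{L(1+z,\chi_h)},$$
where the Euler product $G_h$ converges absolutely and is $\lessapprox1$ for $\operatorname{Re}z\ge-1/25$. Apply Perron's formula at height $H/2$, and move the contour to $\operatorname{Re}z=-1/25$. This gives
$$\sum_{q\le\sqrt H}s_h(q)=\frac{G_h(0)}{L(1,\chi_h)}+O(H^{-1/100}).$$
The main term equals $\mathfrak S_0(h)$, since the Euler product for $L(1,\chi_h)$ converges. ∎

Now let $X,H$ be as in Theorem 1. We may discard the shifts $h\le H(\log X)^{-C}$. The terms $n\le X^{1/2}(\log X)^{-C-2}$ contribute an acceptable error. Cover the rest by $O((\log\log X)^2)$ dyadic blocks $n\sim N$, $h\sim H'$. For large $X$, each block satisfies $N^{26/29+\varepsilon}\le H'\le N^{4/3}$.

Let $b_n=\Lambda(n)$ or $b_n=1$, according to the case. By the Siegel–Walfisz theorem, or trivially when $b_n=1$,
$$\sum_{n\sim N}b_n\Lambda_P(n^2+h)=N\sum_{q\le P}s_h(q)+O(NL^{-C-1}).$$
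Apply Theorem 2 with $\xi_n=b_n/\log X$, with $3C+5$ in place of $C$, and with $C_1\ge8C+8$ sufficiently large. Chebyshev's inequality and Lemma 9 give
$$\sum_{n\sim N}b_n\Lambda(n^2+h)=\mathfrak S_0(h)N+O(NL^{-C-1})$$
for all but $O(H'L^{-C-1})$ integers $h\sim H'$.

For these $h$, Lemma 9 and (16) also give $\mathfrak S_0(h)\ll\log P$. So the discarded range of $n$ affects the main term acceptably. Summing over the blocks proves Theorem 1. ∎
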